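\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\TT{\mathbb{T}}
\def\calA{\mathcal{A}}
\def\calB{\mathcal{B}}
\def\calD{\mathcal{D}}
\def\calG{\mathcal{G}}
\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calV{\mathcal{V}}
\def\Hs{\mathcal{H}_{\rm sym}}
\def\eps{\varepsilon}
\def\rme{\mathrm{e}}
\def\rmi{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}[theorem]{Main Result}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{deff}{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Lorenz attractors in Rayleigh--B\'enard convection]{Lorenz attractors near the onset of Rayleigh--B\'enard convection for every Prandtl number}
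\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boussinesq equations for a horizontally periodic fluid layer that is heated uniformly from below between stress-free plates. This is the problem from which Lorenz obtained his equations by truncation. We prove that the untruncated three-dimensional problem has Lorenz attractors, for every Prandtl number and at Rayleigh numbers arbitrarily close to onset. No force or heat source is added: only the period lattice and the Rayleigh number are chosen. The attractors lie in the class of flows that are symmetric under a half-turn about the vertical axis, and they are contained in asymptotically stable sets of the unrestricted problem. The proof is free of computer assistance. It constructs lattices on which five rolls are critical, and unfolds a triple zero eigenvalue created by their interaction through the mean flow. For Prandtl numbers up to $9/5$ we also obtain the Lorenz equations at the classical parameter values, with arbitrarily small error, on an attracting invariant manifold.
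\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A layer of fluid heated from below is one of the oldest examples of pattern formation, and it is the origin of the best known example of deterministic chaos. Lorenz \cite{Lor63} kept three Fourier modes in Saltzman's formulation \cite{Sal62} of Rayleigh's convection problem \cite{Ray16} and arrived at
\begin{equation}\label{e:lorenz}
\dot y_1=\sigma_L(y_2-y_1),\qquad \dot y_2=r_Ly_1-y_2-y_1y_3,\qquad \dot y_3=-b_Ly_3+y_1y_2 .
\end{equation}
Tucker \cite{Tuc02} proved that \eqref{e:lorenz} has a strange attractor at $(\sigma_L,b_L,r_L)=(10,8/3,28)$. However, the truncation is not justified at these values, and simulations show that its chaos can disappear when more modes are retained \cite{CHLO84}. This leaves the question whether the convection equations themselves have a Lorenz attractor, or any chaotic invariant set. To our knowledge, neither has been proved for any values of the parameters. In this paper we answer the question for the three-dimensional layer.

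Specifically, we consider
\begin{equation}\label{e:RB}
\left\{
\begin{aligned}
\partial_t u+u\cdot\nabla u+\nabla \mathsf{p}&=\sigma\Delta u+\sigma R\,T\mathbf{e}_3,\qquad \nabla\cdot u=0,\\
\partial_t T+u\cdot\nabla T&=\Delta T+w,\\
\partial_{x_3}v=0,\quad w=T&=0\qquad\text{at } x_3=0,\pi ,
\end{aligned}
\right.
\end{equation}
for $x=(x_1,x_2)\in\R^2$ and $0<x_3<\pi$. Here $u=(v,w)\in\R^2\times\R$ is the velocity, $T$ is the deviation of the temperature from the conduction profile, $\sigma>0$ is the Prandtl number and $\pi^4R$ is the Rayleigh number. Convection sets in at $R=27/4$. Solutions are periodic in $x$, with wave vectors in a lattice $\LL\subset\R^2$, and $v$ has zero mean. Once the fluid is given, the only parameters are $R$ and $\LL$.

The phase space $\calH$ consists of the fields $\Psi=(v,w,T)$ of class $H^2$ that satisfy these conditions. We write $\Hs$ for the invariant subspace fixed by the {\bf half-turn}
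\[
(v,w,T)(x,x_3)\mapsto(-v,w,T)(-x,x_3).
\]
For planar flows this is the reflection symmetry of Lorenz's three modes. It removes the neutral directions that come from horizontal translations.

The dynamics that we find in \eqref{e:RB} is that of the {\bf extended Lorenz model}
\begin{equation}\label{e:EL}
\dot X=Y,\qquad \dot Y=X-\lambda Y-XZ-X^3,\qquad \dot Z=-\alpha(Z-\rho X^2).
\end{equation}
For $r_L>1$, put $\Omega^2=\sigma_L(r_L-1)$, $X=y_1/(\sqrt2\,\Omega)$ and $Z=(\sigma_Ly_3-y_1^2/2)/\Omega^2$. In the time $\Omega t$, system \eqref{e:lorenz} becomes \eqref{e:EL} with
\begin{equation}\label{e:dict}
\alpha=b_L/\Omega,\qquad \lambda=(\sigma_L+1)/\Omega,\qquad \rho=2\sigma_L/b_L-1 .
\end{equation}
The classical values correspond to $\rho=13/2$.

\subsection{Main results}
We say that \eqref{e:RB} \emph{realises} \eqref{e:EL} if, for suitable lattices and $R$ arbitrarily close to $27/4$, it has an attracting three-dimensional invariant manifold in $\Hs$ on which the flow is arbitrarily close to \eqref{e:EL}; see Definition~\ref{d:real}. The following statement collects Theorem~\ref{t:range}, Theorem~\ref{t:chaos} and Proposition~\ref{p:full}.

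\begin{main}\label{main}
Let $\sigma>0$ be arbitrary.
\begin{itemize}
\item[(a)] \underline{Lorenz dynamics:} There is $\rho_*=\rho_*(\sigma)>0$ such that \eqref{e:RB} realises \eqref{e:EL} for all $\alpha,\lambda>0$ and $0<\rho<\rho_*$.
\item[(b)] \underline{Lorenz attractors:} For every $\eps_0>0$ there is a non-empty open set of pairs $(\LL,R)$ with $27/4<R<27/4+\eps_0$ for which \eqref{e:RB} has a Lorenz attractor in $\Hs$. In particular, \eqref{e:RB} has infinitely many periodic orbits and a compact invariant set of positive topological entropy. The attractor is contained in a compact invariant set that is asymptotically stable in all of $\calH$.
\item[(c)] \underline{The classical parameters:} If $\sigma\le 9/5$, then one can take $\rho_*>13/2$. Thus \eqref{e:RB} realises \eqref{e:lorenz} with $(\sigma_L,b_L,r_L)=(10,8/3,28)$.
\end{itemize}
\end{main}

The mechanism is as follows. Two nearly parallel rolls with slightly different wave numbers drive a horizontal flow that is independent of $x_3$. Stress-free plates hardly damp this mean flow, and it transfers energy from the shorter roll to the longer one. We arrange that two such pairs of rolls share the same mean flow. One pair settles to a steady state, and the other grows out of it in a Takens--Bogdanov bifurcation, which provides $X$ and $Y$. A fifth roll of small amplitude responds slowly to the other four and provides $Z$.

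\begin{remark}[Scope]
The variables $X,Y,Z$ are not Lorenz's three modes, and $\sigma_L$ is not the Prandtl number of the fluid. The flows are three-dimensional, the period cells are large, and we give no lower bound on the size of the parameter sets. Outside $\Hs$ we prove stability of a set that contains the Lorenz attractor, but we do not claim that all of this larger set is chaotic.
\end{remark}

\subsection{Relation to previous work}
Our strategy is taken from the work of Chirilus-Bruckner, van Heijster and Rademacher \cite{CvHR24} on fronts in reaction-diffusion systems. They use weakly coupled additional components to raise the multiplicity of a zero eigenvalue until a nilpotent organising center appears. They then read the decisive normal form coefficients off the existence condition for uniformly travelling fronts and the characteristic equation, and conclude by a theorem on ordinary differential equations. Here the additional components are rolls, selected by the period lattice. Convection is not treated in \cite{CvHR24}, but its outlook suggests that a zero eigenvalue with more than one eigenvector should lead to Lorenz-type motion of fronts. Our organising center is of this kind.

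That \eqref{e:EL} is a normal form for a triple zero eigenvalue with a reflection symmetry is due to Shil'nikov, Shil'nikov and Turaev \cite{SST93}. The Lorenz attractor in \eqref{e:EL} for small $\rho>0$ was established analytically by Ovsyannikov and Turaev \cite{OT17}, and part (b) rests on their theorem.

The importance of the mean flow between stress-free plates was discovered by Siggia and Zippelius \cite{SZ81,ZS83}. Its effect on the stability of rolls is analysed in \cite{BB84,Ber94,Mie97,Pod10}, and irregular convection close to onset has been observed numerically at low Prandtl number \cite{BKZ92,XLG97}. The interaction coefficient of two rolls of equal wave number, which we rederive in Appendix~\ref{a:coef}, goes back to \cite{SLB65}.

\subsection{Related work on chaos in fluid equations}
Obtaining chaos in convection from a degenerate bifurcation is an idea of Arneodo, Coullet, Spiegel and Tresser \cite{ACST85}; see also \cite{Ruc92} for Lorenz-type systems. These asymptotic studies concern convection with a competing effect, such as a solute, rotation or a magnetic field. Without one, the linearisation at the conduction state is self-adjoint and has no Jordan blocks. Ours therefore has to be found at a secondary bifurcation. Lorenz-like dynamics has also been studied in a model of a thin heated loop \cite{YYM87}.

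The closest rigorous results that we know are the following. Vakulenko \cite{Vak19} realises all structurally stable dynamics in a two-dimensional Boussinesq system, by designing a space-dependent heat source and a space-dependent perturbation of gravity; see \cite{Vak15} for Marangoni flows. Cadiot \cite{Cad26} gives a computer-assisted proof of a transverse homoclinic orbit, in a symmetry class, for the Navier--Stokes equations with Kolmogorov forcing. This yields a horseshoe, but not an attractor. Problem \eqref{e:RB} contains no function that could be designed, and our task is to control the dynamics with four real parameters.

\subsection{Outline and approach}
In \S\ref{s:lattice} we use Kronecker's theorem to construct lattices on which exactly five rolls are critical, and we determine which growth rates can be produced near them. In \S\ref{s:inter} we reduce \eqref{e:RB} to amplitude equations, locate a steady state with a triple zero eigenvalue, and evaluate the existence functions for nearby steady states. In \S\ref{s:chaos} we show that these functions determine $\rho$, and prove Main Result~\ref{main}. Open questions are collected in \S\ref{s:disc}. Two computations are deferred to the appendices.

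\subsection{Notation, definitions, conventions}

\begin{deff}[Realisation]\label{d:real}
For fixed $\sigma$, system \eqref{e:RB} realises \eqref{e:EL} if the following holds for every closed ball $\calB\subset\R^3$, every $N\in\mathbb N$ and every $\eps_0>0$. For a non-empty open set of $(\LL,R)$ with $27/4<R<27/4+\eps_0$, there are a $C^N$ embedding $\Phi:\calB\to\Hs$ and a vector field $F$ on $\calB$ such that
\begin{itemize}
\item[(i)] $F$ is $\eps_0$-close in $C^N$ to the right hand side of \eqref{e:EL};
\item[(ii)] $\Phi$ maps orbits of $F$ to solutions of \eqref{e:RB}, after a constant positive rescaling of time;
\item[(iii)] $\Phi(\calB)$ is part of a three-dimensional locally invariant manifold that exponentially attracts solutions in $\Hs$ for as long as they remain near it.
\end{itemize}
\end{deff}

\begin{deff}[Lorenz attractor]\label{d:LA}
A three-dimensional flow has a Lorenz attractor if it satisfies, on an absorbing region, the conditions of the geometric model of Afraimovich, Bykov and Shil'nikov \cite{ABS82}, as recalled in \cite[\S2]{OT17}. System \eqref{e:RB} has a Lorenz attractor in $\Hs$ if this holds on a manifold as in Definition~\ref{d:real}(iii).
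\end{deff}

These conditions persist under small smooth perturbations, symmetric or not. They imply that the region contains a compact transitive set with an equilibrium, dense periodic orbits and hyperbolic subsets of positive entropy. Every orbit in the region tends to this set or to a possibly empty hyperbolic set of saddle type \cite{ABS82}.

\begin{remark}[Order of the small parameters]
Four small parameters appear, and they are chosen in this order: the angle $\theta$ between the pairs of rolls, the splitting $h$ within a pair, the distance $\eps$ from the organising center, and the amplitude $\delta$. Center manifolds are only used at a fixed lattice, so no uniformity in $\theta$ or $h$ is required of them.
\end{remark}

Throughout, $\sigma$ is fixed and
\begin{equation}\label{e:gamma}
g_0:=\frac{\sigma}{2(1+\sigma)},\qquad \gamma:=\frac1{\sigma g_0}=\frac{2(1+\sigma)}{\sigma^2},\qquad g_*:=\frac{293}{256}-\frac9{16\sigma}-\frac3{4\sigma^2}.
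\end{equation}

\section{Existence of critical lattices}\label{s:lattice}

\subsection{The conduction state: linear structure}
After applying the Leray projection $\mathbb P$, we write \eqref{e:RB} as
\[
\partial_t\Psi=\calL\Psi+\calN(\Psi,\Psi),\qquad \calN(\Psi,\Psi')=-\big(\mathbb P(u\cdot\nabla u'),\,u\cdot\nabla T'\big).
\]
The operator $\calL$ has compact resolvent and is self-adjoint for the inner product $\langle\Psi,\Psi'\rangle$ given by the spatial average of $\sigma^{-1}u\cdot\overline{u'}+R\,T\overline{T'}$.

Its spectrum is classical. For $k\in\LL\setminus\{0\}$, $K=|k|^2$ and vertical wave number $j\ge1$, there are two eigenvalues, which solve
\begin{equation}\label{e:disp}
\big(\Lambda+\sigma(K+j^2)\big)\big(\Lambda+K+j^2\big)=\frac{\sigma RK}{K+j^2}.
\end{equation}
All remaining modes decay by pure diffusion. For $R<108$ the only eigenvalue that can be non-negative is the larger root $\Lambda(K,R)$ with $j=1$. It has the sign of $R-R_c(K)$, where $R_c(K)=(1+K)^3/K$. The function $R_c$ decreases to its minimum $27/4$ at $K=1/2$ and then increases. On the curve $R=R_c(K)$ we have
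\begin{equation}\label{e:LK}
\partial_R\Lambda>0,\qquad \partial_K\Lambda=\frac{\sigma}{1+\sigma}\Big(\frac1K-2\Big),
\end{equation}
and the eigenfunction is the roll
\begin{equation}\label{e:roll}
\Psi_k=\Big(\frac{\rmi k}{K}\cos x_3,\ \sin x_3,\ \frac{\sin x_3}{1+K}\Big)\rme^{\rmi k\cdot x}.
\end{equation}
Both complex conjugation and the half-turn map $\Psi_k$ to $\Psi_{-k}$.

\subsection{Five critical rolls}
For small $h,\theta$ and $r>1$ we introduce the wave vectors
\begin{equation}\label{e:five}
\begin{aligned}
k_a&=\kappa\big(1,\theta(1-h)\big), & k_c&=\kappa\big(1,-\theta(1-h)\big),\\
k_b&=\kappa\big(1,\theta(1+h)\big), & k_d&=\kappa\big(1,-\theta(1+h)\big),\\
k_e&=\kappa\Big(\sqrt{1+\theta^2((1+h)^2-r^2)},\ \theta r\Big).
\end{aligned}
\end{equation}
Then $k_a,k_c$ have squared length $K_-$ and $k_b,k_d,k_e$ have squared length $K_+$, where $K_\pm=\kappa^2(1+\theta^2(1\pm h)^2)$. The number $\tau=(K_+/K_-)^{1/3}$ does not depend on $\kappa$. We fix $\kappa>0$ by
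\begin{equation}\label{e:Kpm}
K_-=\frac1{\tau(\tau+1)},\qquad K_+=\frac{\tau^2}{\tau+1},
\end{equation}
which gives $R_c(K_-)=R_c(K_+)=:R_0$. Both $\kappa$ and $R_0$ are smooth in $(h,\theta)$ and even in $h$. If $h\theta=0$, then $K_\pm=1/2$ and $R_0=27/4$. If $h,\theta>0$, then $K_-<1/2<K_+$ and $R_0>27/4$.

For $h,\theta>0$ we call a lattice \emph{critical}, with data $(h,\theta,r)$, if its intersection with the closed annulus $K_-\le|k|^2\le K_+$ is exactly $\{\pm k_a,\dots,\pm k_e\}$. At $R=R_0$ the kernel of $\calL$ then has real dimension ten, and the rest of the spectrum is negative.

\begin{lemma}[Critical lattices]\label{l:lattice}
Let $n\ge20$ be an integer and set
\begin{equation}\label{e:thetan}
\theta_n(r):=\frac1n\sqrt{\frac{2n-1}{r^2-1}} .
\end{equation}
For all but countably many $\bar r>\sqrt2$ there is a sequence of critical lattices whose data converge to $(0,\theta_n(\bar r),\bar r)$.
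\end{lemma}

\begin{proof}
Let $m$ be a large even integer, $h=1/m$, and let $\theta$ be close to $\bar\theta=\theta_n(\bar r)$. Consider the lattice
\[
\LL=\Big\{\kappa\Big(\frac jn,\,2\theta hy\Big):\ j\in\Z,\ y\in\frac j{2n}+\Z\Big\}.
\]
We refer to $j$ as the column, and by symmetry we only consider $j\ge0$. In column $n$, the annulus is given by $(m-1)/2\le|y|\le(m+1)/2$ and $y$ is a half-integer. This yields exactly $k_a,\dots,k_d$. Since $\bar r>\sqrt2$, we have $1+\bar\theta^2<(1+1/n)^2$. Hence the columns $j>n$ miss the annulus for large $m$.

For $0\le j<n$ put $r_j^2=1+(n^2-j^2)/(n\theta)^2$, so that $r_{n-1}=\bar r$ at $\theta=\bar\theta$. A point of column $j$ lies in the annulus if and only if $y_j^-\le|y|\le y_j^+$, where
\[
y_j^\pm=\frac m2\sqrt{r_j^2\pm2h+h^2}=\frac{mr_j}2\pm\frac1{2r_j}+\calO(h).
\]
The possible values of $|y|$ belong to $\pm j/(2n)+\Z$. We have $r_j>\sqrt2$ and
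\[
r_j^2-1=(r_{n-1}^2-1)\frac{n^2-j^2}{2n-1}>\frac{n-j}2,
\]
so $r_j>2$ for $j\le n-6$. Put $\varphi_j=1/2$ for $j<n/2$ and $\varphi_j=0$ for $n/2\le j\le n-2$. The distance from $\varphi_j$ to $\pm j/(2n)+\Z$ is at least $1/4$ in all cases, and at least $3/8$ if $j\ge n-5$. It therefore exceeds $1/(2r_j)$. Finally, put $\varphi_{n-1}=(n-1)/(2n)-1/(2\bar r)$.

As functions of $\theta^{-2}$, the $r_j$ have distinct branch points, so $1,r_0,\dots,r_{n-1}$ are linearly independent analytic functions. Their values at $\bar\theta$ are thus rationally independent for all but countably many $\bar r$. By Kronecker's theorem there is a sequence of even $m\to\infty$ along which $mr_j(\bar\theta)/2\to\varphi_j$ modulo $1$ for all $j$. In particular, $y_{n-1}^+\to(n-1)/(2n)$ modulo $1$. Since $|\partial_\theta y^+_{n-1}|$ is comparable to $m$, a change of $\theta$ by $o(1/m)$ makes this congruence exact. It moves the other $y_j^\pm$ by $o(1)$.

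For large $m$ in the sequence, the columns $j\le n-2$ now miss the annulus. In column $n-1$ the point $y=y_{n-1}^+$ is $k_e$, with $r=2hy^+_{n-1}\to\bar r$. The next smaller value of $|y|$ is $y_{n-1}^+-(n-1)/n$. It lies below $y^-_{n-1}$ because $1/\bar r<19/20$.
\end{proof}

\subsection{Linear unfolding}
Up to rotation, the lattices near $\LL$ are $(\mathrm{Id}+P)^{1/2}\LL$ with $P$ a small symmetric matrix, and $|k|^2$ changes by $k\cdot Pk$. To first order in $(P,\check R)$, where $\check R=R-R_0$, the five critical eigenvalues are
\begin{equation}\label{e:mu}
\mu_j=\partial_K\Lambda\;k_j\cdot Pk_j+\partial_R\Lambda\;\check R,\qquad j\in\{a,b,c,d,e\},
\end{equation}
with the derivatives evaluated at $(|k_j|^2,R_0)$.

\begin{lemma}[Accessible growth rates]\label{l:unfold}
For the lattices of Lemma~\ref{l:lattice}, the map $(P,\check R)\mapsto\mu$ is an isomorphism onto the hyperplane
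\[
\calV=\{\mu\in\R^5:\ \mu_b-\mu_d+\omega(\mu_a-\mu_c)=0\},\qquad \omega=\frac{1+h}{1-h}\,\frac{2\tau+1}{\tau^2(\tau+2)} .
\]
The function $\omega$ is smooth in $(h,\theta)$, and $\omega(-h,\theta)=1/\omega(h,\theta)$.
\end{lemma}

\begin{proof}
We have
\[
\mu_b-\mu_d=4\kappa^2\theta(1+h)P_{12}\,\partial_K\Lambda(K_+,R_0),\qquad
\mu_a-\mu_c=4\kappa^2\theta(1-h)P_{12}\,\partial_K\Lambda(K_-,R_0).
\]
By \eqref{e:Kpm}, $1/K_--2=(\tau-1)(\tau+2)$ and $1/K_+-2=-(\tau-1)(2\tau+1)/\tau^2$. With \eqref{e:LK} this shows that the range lies in $\calV$. The symmetry of $\omega$ follows since $h\mapsto-h$ inverts $\tau$.

It remains to prove injectivity. If $\mu=0$, then $P_{12}=0$. The vectors $k_b$ and $k_e$ have equal length and different positive first components, so $\mu_b=\mu_e$ gives $P_{11}=P_{22}$. Now \eqref{e:mu} reads $\check R=P_{11}K_\pm R_c'(K_\pm)$ for both signs. Since $R_c'(K_-)<0<R_c'(K_+)$, we get $P=0$ and $\check R=0$.
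\end{proof}

\section{Interaction of the critical rolls}\label{s:inter}

\subsection{Center manifold reduction}
We denote the rescaled amplitudes of the five rolls by $a,b,c,d,e\in\C$, and their squared moduli by $A,B,C,D,E$. We also set
\[
\eta:=h(1+\theta^2)/\gamma .
\]

\begin{proposition}[Amplitude equations]\label{p:CM}
Fix a lattice from Lemma~\ref{l:lattice} with $h$ small. For $\mu$ in a bounded subset of $\calV$, let $(P,\check R)$ correspond to $\delta^2\mu$ under Lemma~\ref{l:unfold}. For small $\delta$, system \eqref{e:RB} has a locally exponentially attracting center manifold, which is a graph over the fields
\[
\frac{\delta}{\sqrt{g_0}}\Big(\sqrt\eta\,\big(a\Psi_{k_a}+b\Psi_{k_b}+c\Psi_{k_c}+d\Psi_{k_d}\big)+e\Psi_{k_e}\Big)+\mathrm{c.c.}
\]
Its intersection with $\Hs$ corresponds to real amplitudes. In the time $\delta^2t$, the reduced vector field has any prescribed finite smoothness in the amplitudes, $\mu$ and $\delta$. At $\delta=0$ it is
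\begin{equation}\label{e:amp}
\begin{aligned}
\dot a&=G_aa-s_+b\bar cd, &\quad \dot c&=G_cc-s_+\bar abd, &\quad \dot e&=G_ee,\\
\dot b&=G_bb+s_-ac\bar d, & \dot d&=G_dd+s_-a\bar bc,
\end{aligned}
\end{equation}
where $s_\pm\in\R$ and each $G_j-\mu_j$ is a real linear form in $(A,B,C,D,E)$.
\end{proposition}

\begin{proof}
Multiplying $x$ and $v$ by $(\mathrm{Id}+P)^{1/2}$ transfers the problem to the fixed lattice. This preserves the divergence and the advection operator, while the Laplacian and the Leray projection depend smoothly on $P$. The center manifold theorem with parameters and symmetries therefore applies; see \cite[Ch.~2]{HI11} and, for the attraction, \cite[Ch.~6]{Hen81}.

By translation symmetry the linear part of the reduced equation is diagonal, with entries $\delta^2\mu_j+\calO(\delta^4)$. At $(P,\check R)=0$ there are no quadratic terms, because $\calN(\Psi_k,\Psi_l)$ only contains the vertical wave numbers $0$ and $2$. Hence the rescaled vector field extends smoothly to $\delta=0$, where the linear and cubic terms remain. The half-turn acts by complex conjugation of the amplitudes, so all coefficients are real.

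A cubic term requires four critical wave vectors with sum zero. The first component of $k_a,\dots,k_d$ is $\kappa$, and that of $k_e$ is $\kappa(1-1/n)$. The relation must therefore have the form $k+p=l+k'$ with $k,l,p,k'$ from \eqref{e:five}, and $k_e$ occurs equally often on both sides. Comparing second components, the only case with $\{k,p\}\ne\{l,k'\}$ is $k_a+k_c=k_b+k_d$. This gives \eqref{e:amp}.
\end{proof}

The coefficients of \eqref{e:amp} depend on the lattice only through $(h,\theta,r)$. We need them explicitly only when $h=0$ or $\theta=0$.

\begin{lemma}[Cubic coefficients]\label{l:coef}
For $r$ in a compact subset of $(1,\infty)$, the coefficients of \eqref{e:amp} extend to smooth functions of $(h,\theta,r)$ for small $h,\theta$ of either sign, with the following properties.
\begin{itemize}
\item[(i)] (Limit $h=0$) At $h=0$ we have $s_\pm=1$ and
\begin{align*}
G_a&=\mu_a+B-g_1E, & G_c&=\mu_c+D-g_2E,\\
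G_b&=\mu_b-A-g_1E, & G_d&=\mu_d-C-g_2E,
\end{align*}
where $g_1,g_2=2+\calO(\theta^2)$ and $g_1-g_2=2g_*r\theta^2+\calO(\theta^3)$. Moreover,
\[
G_e=\mu_e-E-\eta\big(g_1(A+B)+g_2(C+D)\big),
\]
up to an error $\calO(h)$ in the coefficient of $E$ and errors $\calO(h^2)$ in the others.
\item[(ii)] (Limit $\theta=0$) At $\theta=0$ we have $s_\pm=1+h^2\pm2\eta$ and, with $\Sigma=A+B+C+D$,
\begin{align*}
G_a&=\mu_a+B+h^2D-\eta(2\Sigma-A)-(2-\iota_a)E,\\
G_b&=\mu_b-A-h^2C-\eta(2\Sigma-B)-2E,\\
G_c&=\mu_c+D+h^2B-\eta(2\Sigma-C)-(2-\iota_c)E,\\
G_d&=\mu_d-C-h^2A-\eta(2\Sigma-D)-2E,
\end{align*}
where $\iota_a=4\gamma h/(r-1+h)^2$ and $\iota_c=4\gamma h/(r+1-h)^2$.
\item[(iii)] (Parity) On $\{e=0\}$, system \eqref{e:amp} is unchanged if one exchanges the labels $a\leftrightarrow b$ and $c\leftrightarrow d$ and reverses the signs of $h$, $\mu$ and time.
\item[(iv)] (Self-interaction) The coefficients of $A$ in $G_a$ and of $B$ in $G_b$ are $-\eta+\calO(h^2)$.
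\end{itemize}
\end{lemma}

\begin{proof}
See Appendix~\ref{a:coef}.
\end{proof}

\subsection{The organising center}\label{s:org}
Until \S\ref{s:full} the amplitudes are real. The second pair of rolls then satisfies
\begin{equation}\label{e:M}
\dot\xi=M\xi,\qquad \xi=\begin{pmatrix}c\\ d\end{pmatrix},\qquad M=\begin{pmatrix}G_c&-s_+ab\\ s_-ab&G_d\end{pmatrix}.
\end{equation}

We consider steady states of \eqref{e:amp} with $\xi=0$, $a,b>0$ and $AB=1$. Prescribe $A$, the value $E_0\ge0$ of $E$, and the value $\ell$ of $G_c$. The four conditions $G_a=G_b=G_e=0$ and $G_c=\ell$ determine $\mu_a,\mu_b,\mu_e$ and $\mu_c$, and the condition $\mu\in\calV$ then determines $\mu_d$. We thus have a smooth family of accessible parameters with steady states, indexed by $(A,\ell,E_0)$.

\begin{lemma}[Triple zero eigenvalue]\label{l:org}
Let $\varsigma\in\{1,-1\}$. For small $h,\theta$ there are locally unique smooth functions $A=1+\calO(h)$ and $\ell=\varsigma+\calO(h)$ such that $\tr M=\det M=0$ at $E_0=0$. The map $(A,\ell,E_0)\mapsto(\tr M,\det M,E_0)$ is a local diffeomorphism there. For $h>0$, the linearisation of \eqref{e:amp} in $\R^5$ at this steady state has a triple zero eigenvalue and two eigenvalues with negative real part.
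\end{lemma}

\begin{proof}
At $h=0$ and $E_0=0$ we have $\omega=1$, $\mu_a=-B$ and $\mu_b=A$. Hence
\[
\tr M=A-1/A,\qquad \det M=\ell(\tr M-\ell)+1 .
\]
Both vanish at $(A,\ell)=(1,\varsigma)$, where the Jacobian determinant is $-4\varsigma$. The implicit function theorem gives the first two claims. The linearisation is block diagonal. The $\xi$-block is nilpotent and the $e$-block is zero. By Lemma~\ref{l:coef}(i),(iv), the $(a,b)$-block has determinant $4+\calO(h)$ and trace $-4\eta+\calO(h^2)$.
\end{proof}

We call this steady state the \emph{organising center} of type $\varsigma$, and denote its parameter by $\mu^0$ and its matrix by $M_0$. There $G_c=-G_d=\ell$ and $\ell^2=s_+s_-$. The kernel of $M_0$ is spanned by $\xi_0=(\sqrt{s_+},\,\ell/\sqrt{s_+})^t$.

\subsection{Existence functions}\label{s:ex}
Fix $\mu=\mu^0$ and put $\xi=\sqrt I\,\xi_0$, that is,
\begin{equation}\label{e:I}
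C=s_+I,\qquad D=s_-I,\qquad cd=\ell I .
\end{equation}
For small $(I,E)$, the steady state equations for the first pair,
\begin{equation}\label{e:steady}
G_a=s_+\ell I\sqrt{B/A},\qquad G_b=-s_-\ell I\sqrt{A/B},
\end{equation}
determine $(A,B)$ as a smooth function of $(I,E)$. Substituting it defines the \emph{existence functions}
\[
\calD(I,E):=\det M=G_cG_d+s_+s_-AB,\qquad \calG(I,E):=G_e .
\]
To leading order, their common zeros describe steady states that involve all five rolls. We write $\calD_I,\calD_E,\calG_I,\calG_E$ for their partial derivatives at $(0,0)$.

\begin{lemma}[Derivatives of the existence functions]\label{l:ex}
The quantities $\calD_I/\eta^2$, $\calD_E/\eta$, $\calG_I/\eta$ and $\calG_E$ are smooth in $(h,\theta,r)$, including at $h=0$. At $h=0$,
\[
\calG_E=-1,\qquad \calG_I/\eta=-2(\varsigma g_1+g_2).
\]
At $h=\theta=0$,
\begin{align*}
\varsigma&=1: & \frac{\calD_I}{\eta^2}&=18+24\gamma, & \frac{\calD_E}\eta&=8\Big(1+\gamma-\frac{\gamma^2(r^2+1)}{(r^2-1)^2}\Big),\\
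\varsigma&=-1: & \frac{\calD_I}{\eta^2}&=14-8\gamma^2, & \frac{\calD_E}\eta&=8\Big(1-\frac{2\gamma^2r}{(r^2-1)^2}\Big).
\end{align*}
\end{lemma}

\begin{proof}
See Appendix~\ref{a:ex}.
\end{proof}

\section{Chaotic convection}\label{s:chaos}

\subsection{Scaling transformation}
Near the organising center, $\alpha$ and $\lambda$ can be set freely by Lemma~\ref{l:org}. The remaining coefficient $\rho$ is a property of the lattice, and it can be read off the existence functions.

\begin{proposition}[Reduction to the extended Lorenz model]\label{p:scale}
Fix a lattice as in Proposition~\ref{p:CM} and an organising center with $\calD_I>0$, $\calD_E\ne0$ and $\calG_E<0$. Let $\alpha,\lambda>0$ and
\begin{equation}\label{e:rho}
\rho=\rho_\varsigma(h,\theta,r):=-\frac{\calD_E\,\calG_I}{\calD_I\,\calG_E}.
\end{equation}
Then, for any $\calB$, $N$ and $\eps_0$, properties (i)--(iii) of Definition~\ref{d:real} hold on non-empty open sets of parameters arbitrarily close to $(\LL,R_0)$.
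\end{proposition}

\begin{proof}
{\bf Second center manifold.} We regard $\mu\in\calV$ and $\delta$ as parameters of the real five-dimensional system from Proposition~\ref{p:CM}. By Lemma~\ref{l:org}, it has an exponentially attracting center manifold near the organising center. On this manifold, $(A,B)$ is a function of $(\xi,e,\mu,\delta)$ of any prescribed finite smoothness. For $\delta=0$ the system commutes with $\xi\mapsto-\xi$ and with $e\mapsto-e$. With a symmetric cut-off, the function is then even in $\xi$ and in $e$. After a loss of derivatives, we may write it as $(A,B)=V(\xi,E,\mu)$. We first set $\delta=0$.

{\bf Parameters and coordinates.} By Lemma~\ref{l:org}, for small $\eps>0$ there is $\mu^\eps=\mu^0+\calO(\eps)$ in $\calV$ with a steady state whose matrix $M_\eps$ and level $E_0$ satisfy
\[
\tr M_\eps=-\eps\lambda,\qquad \det M_\eps=-\eps^2,\qquad E_0=\frac{\eps\alpha}{2|\calG_E|}.
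\]
This steady state lies on the center manifold. Let $\zeta_1$ and $\zeta_2$ be the first components of $\xi/\sqrt{s_+}$ and $M_\eps\xi/\sqrt{s_+}$. These are linear coordinates, and $\xi=\zeta_1\xi_0+\calO(|\zeta_2|+\eps|\zeta_1|)$. We scale
\begin{equation}\label{e:scaling}
\zeta_1=\frac{\eps X}{\sqrt{\calD_I}},\qquad \zeta_2=\frac{\eps^2Y}{\sqrt{\calD_I}},\qquad \check E:=E-E_0=\frac{\eps^2Z}{\calD_E}.
\end{equation}
For $(X,Y,Z)\in\calB$ and small $\eps$ we have $E>0$, and we take $e=\sqrt E$. All errors below are measured in $C^N(\calB)$.

{\bf Identification of the coefficients.} At $\eps=0$ the linear part of the flow on the center manifold is $\dot\zeta_1=\zeta_2$, $\dot\zeta_2=0$, $\dot E=0$, and $\dot E$ is divisible by $E$. Hence the time derivative of $V$ contains neither of the monomials $\zeta_1^2$ and $E$. At these two monomials, the invariance equation for $V$ is therefore the linearisation of \eqref{e:steady} with $I=\zeta_1^2$. It follows that
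\[
M=M_\eps+M_1+\calO(\eps^3),\qquad G_e=\calG_I\zeta_1^2+\calG_E\check E+\calO(\eps^3),
\]
where $M_1=\zeta_1^2\,\partial_IM+\check E\,\partial_EM=\calO(\eps^2)$, with derivatives taken as in \S\ref{s:ex}. The matrix $M_0$ has range $\R\xi_0$ and adjugate $-M_0$. Thus
\[
M_0M_1\xi_0=\tr(M_0M_1)\,\xi_0=-(\calD_I\zeta_1^2+\calD_E\check E)\,\xi_0 .
\]
Using \eqref{e:M}, the Cayley--Hamilton theorem for $M_\eps$, and $\dot E=2EG_e$, we obtain
\begin{align*}
\dot\zeta_1&=\zeta_2+\calO(\eps^3),\\
\dot\zeta_2&=\eps^2\zeta_1-\eps\lambda\zeta_2-(\calD_I\zeta_1^2+\calD_E\check E)\zeta_1+\calO(\eps^4),\\
\dot E&=2E_0(\calG_I\zeta_1^2+\calG_E\check E)+\calO(\eps^4).
\end{align*}
In the variables \eqref{e:scaling}, and with time rescaled by $\eps$, this is \eqref{e:EL} with \eqref{e:rho}, up to $\calO(\eps)$.

{\bf Return to \eqref{e:RB}.} Fix $\eps$ so that this error is less than $\eps_0/2$. The vector field on the center manifold depends continuously on $(\mu,\delta)$ in $C^N$. The error therefore stays below $\eps_0$ for small $\delta>0$ and all $\mu\in\calV$ near $\mu^\eps$. For fixed $\delta$, these $\mu$ correspond to an open set of $(P,\check R)$ by Lemma~\ref{l:unfold}. The embedding $\Phi$ is the composition of \eqref{e:scaling} with the two center manifolds, both of which attract.
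\end{proof}

\subsection{The range of the coupling constant}

\begin{theorem}[Realisation for every Prandtl number]\label{t:range}
For every $\sigma>0$ there is $\rho_*>0$ such that \eqref{e:RB} realises \eqref{e:EL} for all $\alpha,\lambda>0$ and $\rho\in(0,\rho_*)$. If $\gamma\ge1$, that is $\sigma\le1+\sqrt3$, one can take
\begin{equation}\label{e:rhostar}
\rho_*=\frac{32(3\gamma^2-\gamma-1)}{9+12\gamma}.
\end{equation}
\end{theorem}

\begin{proof}
Fix $\alpha$ and $\lambda$. By Definition~\ref{d:real}, the set of realised values of $\rho$ is closed. Choose $\varsigma=1$ if $\gamma\ge1$, and $\varsigma=-1$ if $\gamma<1$. Let $r$ range over a compact subset of $(\sqrt2,\infty)$. By Lemma~\ref{l:ex}, for small $h,\theta$ we have $\calD_I/\eta^2>0$ and $\calG_E<0$, and $\rho_\varsigma$ is smooth up to $h=0$.

For large $n$, the angle $\theta_n(r)$ is small. We apply Proposition~\ref{p:scale} along the sequences of Lemma~\ref{l:lattice}, for which $R_0$ tends to $27/4$ from above. This shows that $\rho_\varsigma(0,\theta_n(r),r)$ is realised whenever it is non-zero, since then $\calD_E\neq0$ for small $h>0$. The countably many exceptional $r$ are included by closedness.

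{\bf Case $\gamma\ge1$.} Letting $n\to\infty$, we realise every non-zero value of
\[
\rho_1(0,0,r)=\frac{32}{9+12\gamma}\Big(\frac{\gamma^2(r^2+1)}{(r^2-1)^2}-1-\gamma\Big),\qquad r>\sqrt2 .
\]
This function tends to \eqref{e:rhostar}, which is positive, as $r\downarrow\sqrt2$. It is negative for large $r$.

{\bf Case $\gamma<1$.} Here $\sigma>2$, so $g_*>0$. Lemma~\ref{l:coef}(i), Lemma~\ref{l:ex} and $n\theta_n(r)^2\to2/(r^2-1)$ give
\[
\lim_{n\to\infty}n\,\rho_{-1}(0,\theta_n(r),r)=\psi(r):=\frac{32\,g_*\,r}{(7-4\gamma^2)(r^2-1)}\Big(1-\frac{2\gamma^2r}{(r^2-1)^2}\Big).
\]
The function $\psi$ is positive on $[2,\infty)$ and tends to zero at infinity. Choose $r'>2$ with $\psi(r')<\psi(2)/4$. For all large $n$, the continuous function $r\mapsto\rho_{-1}(0,\theta_n(r),r)$ on $[2,r']$ takes every value in $[\psi(2)/(3n),\,2\psi(2)/(3n)]$. These intervals overlap, and their union contains an interval $(0,\rho_*)$.
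\end{proof}

\subsection{Lorenz attractors}
We use the following two results on ordinary differential equations.

\begin{lemma}[Known Lorenz attractors]\label{l:known}\leavevmode
\begin{itemize}
\item[(i)] {\rm(\cite[Theorem 1 and \S3.1]{OT17})} For every sufficiently small $\beta>0$ there is a domain in the $(\alpha,\lambda)$-plane in which \eqref{e:EL} with $\rho=\beta/\alpha$ has a Lorenz attractor. Its closure contains a point with $\alpha=1+\calO(\beta)$ and $\lambda>0$.
\item[(ii)] {\rm(\cite{Tuc02})} At $(\sigma_L,b_L,r_L)=(10,8/3,28)$, system \eqref{e:lorenz} has a strange attractor that persists under small smooth perturbations of the vector field.
\end{itemize}
\end{lemma}

\begin{theorem}[Lorenz attractors in Rayleigh--B\'enard convection]\label{t:chaos}
For every $\sigma>0$ and $\eps_0>0$, system \eqref{e:RB} has a Lorenz attractor in $\Hs$ for a non-empty open set of $(\LL,R)$ with $27/4<R<27/4+\eps_0$. If $\sigma\le9/5$, then \eqref{e:RB} also realises the Lorenz equations at the classical parameter values, and hence contains a continuation of their attractor.
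\end{theorem}

\begin{proof}
By Lemma~\ref{l:known}(i) there are $\alpha,\lambda>0$ and $\rho\in(0,\rho_*)$ for which \eqref{e:EL} has a Lorenz attractor. Let $\calB$ contain the absorbing region in its interior, and take $N$ large. By Theorem~\ref{t:range}, we can make $F$ so close to \eqref{e:EL} that the conditions of Definition~\ref{d:LA} persist.

If $\sigma\le9/5$, then $\gamma\ge140/81$. By \eqref{e:rhostar}, the inequality $\rho_*>13/2$ is equivalent to $192\gamma^2-220\gamma-181>0$, which holds for all $\gamma\ge1.71$. The second claim now follows from \eqref{e:dict}, Theorem~\ref{t:range} and Lemma~\ref{l:known}(ii).
\end{proof}

\subsection{Perturbations that break the symmetry}\label{s:full}
We finally show that the restriction to $\Hs$ does not hide an instability of the moduli of the amplitudes. On $\C^5$, system \eqref{e:amp} commutes with the four-dimensional torus $\TT$ of phase rotations $(\phi_a,\dots,\phi_e)$ that satisfy $\phi_a+\phi_c=\phi_b+\phi_d$.

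\begin{proposition}[Stability in the full phase space]\label{p:full}
In the setting of Proposition~\ref{p:scale}, suppose that \eqref{e:EL} has an absorbing region in the interior of $\calB$. Fix a small $\eps$ and $\mu=\mu^\eps$, and let $\calA_\delta\subset\R^5$ be the maximal attractor of the amplitude equations in this region. Let $\mathcal W$ be any neighbourhood of $\TT\calA_0$ in $\C^5$. Then for small $\delta>0$, and for nearby parameters, \eqref{e:RB} has a compact invariant set that is asymptotically stable in $\calH$, contains the solutions given by $\calA_\delta$, and has amplitudes in $\mathcal W$.
\end{proposition}

\begin{proof}
Let $\delta=0$ and $J=\operatorname{Im}(\bar ab\bar cd)$. The terms with $s_\pm$ in \eqref{e:amp} contribute only real terms to the derivative of $\bar ab\bar cd$, so
\[
\dot J=(G_a+G_b+G_c+G_d)\,J .
\]
On $\TT\calA_0$, the quantities $A,\dots,E$ differ by $\calO(\eps^2)$ from their values at the steady state with matrix $M_\eps$. The bracket there equals $-\eps\lambda+\calO(\eps^2)$, and it is thus negative near $\TT\calA_0$.

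Consider a backward orbit that stays in a small neighbourhood of $\TT\calA_0$. It must have $J=0$. Since $\{J=0\}=\TT\R^5$, it is a rotated copy of a real backward orbit that stays close to $\TT\calA_0\cap\R^5$. This set is the union of finitely many images of $\calA_0$ under sign changes, and it is asymptotically stable in $\R^5$. Hence it contains the real orbit.

We have shown that $\TT\calA_0$ contains every backward orbit that stays near it. It is therefore asymptotically stable and has arbitrarily small absorbing neighbourhoods \cite[Ch.~II, \S5]{Con78}. Such a neighbourhood remains absorbing under small changes of $(\mu,\delta)$, and it contains $\calA_\delta$ by upper semicontinuity. Its maximal invariant set is asymptotically stable on the center manifold of Proposition~\ref{p:CM}. Since that manifold attracts exponentially, the set is asymptotically stable in $\calH$.
\end{proof}

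\section{Discussion}\label{s:disc}

\subsection{Summary}
We have shown that Rayleigh's convection problem has Lorenz attractors arbitrarily close to onset, whatever the Prandtl number. The period lattice is used in two ways. Its arithmetic selects five critical rolls (Lemma~\ref{l:lattice}) and fixes the nonlinear coefficient $\rho$ (Theorem~\ref{t:range}). Its small deformations, together with the Rayleigh number, unfold a triple zero eigenvalue and set $\alpha$ and $\lambda$ (Lemmas~\ref{l:unfold} and \ref{l:org}). The mean flow is weak at large Prandtl number, but its effect on a pair of rolls is proportional to $\gamma/h$, so a sufficiently large cell makes it dominant. Computer assistance enters only through Lemma~\ref{l:known}(ii), which is needed for the attractor at the classical values.

\subsection{Outlook}
Three questions remain open. First, the construction needs the weakly damped mean flow of a three-dimensional layer with stress-free plates. It says nothing about no-slip plates or about the planar problem. Second, outside $\Hs$ the cubic amplitude equations have two neutral phases in addition to the translations, and a description of the stable set in Proposition~\ref{p:full} would require the higher order terms that act on them. Third, the bound $\sigma\le9/5$ for the classical parameters comes from the condition $r>\sqrt2$ in Lemma~\ref{l:lattice}. Other families of lattices might remove it.

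\appendix

\section{Proof of Lemma~\ref{l:coef}}\label{a:coef}

Write $K_k=|k|^2$, and let $\Psi^{(1)}=\sum z_k\Psi_k+\mathrm{c.c.}$, summed over the vectors \eqref{e:five}. Since $\calL$ is self-adjoint, the quadratic part of the center manifold is $\Psi^{(2)}=-\calL^{-1}\calN(\Psi^{(1)},\Psi^{(1)})$. The cubic part of $\dot z_{k'}$ is
\begin{equation}\label{e:cubic}
\big\langle\calN(\Psi^{(1)},\Psi^{(2)})+\calN(\Psi^{(2)},\Psi^{(1)}),\Psi_{k'}\big\rangle\big/\|\Psi_{k'}\|^2 .
\end{equation}
Let $u_k$ be the velocity of $\Psi_k$ and $\chi=k\cdot l/K_k$. From \eqref{e:roll},
\begin{equation}\label{e:adv}
u_k\cdot\nabla\Psi_l=\Big[-\frac{1+\chi}2\Big(\frac{\rmi l}{K_l},0,0\Big)+\frac{1-\chi}2\Big(\frac{\rmi l}{K_l}\cos2x_3,\ \sin2x_3,\ \frac{\sin2x_3}{1+K_l}\Big)\Big]\rme^{\rmi(k+l)\cdot x}.
\end{equation}

{\bf Vertical wave number $2$.} Extend $v$ evenly and $w,T$ oddly in $x_3$. The symbols of $\mathbb P$ and $\calL^{-1}$ at the wave vectors $(Q,\pm2)$ are smooth in $Q\in\R^2$, including $Q=0$, and in $R<108$. The contribution of the second term of \eqref{e:adv} to \eqref{e:cubic} is therefore a smooth function of $R$ and the wave vectors involved.

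{\bf Vertical wave number $0$.} Let $k\neq l$ and $Q=k-l$, and let $\mathbf n$ be a unit vector perpendicular to $Q$, so that $k\cdot\mathbf n=l\cdot\mathbf n$. We add the first terms of \eqref{e:adv} for the pairs $(k,-l)$ and $(-l,k)$, project onto $\mathbf n$, and divide by $-\sigma|Q|^2$. This gives the mean flow $z_k\bar z_l\,U\rme^{\rmi Q\cdot x}$ in $\Psi^{(2)}$, with
\begin{equation}\label{e:U}
U=-\frac{\rmi}{2\sigma}\,\frac{K_k-K_l}{|Q|^2}\,\frac{l\cdot\mathbf n}{K_kK_l}\,\mathbf n .
\end{equation}
For $k=l$ there is no mean flow. Mean flows with wave vector $k+l$ are given by \eqref{e:U} with $-l$ in place of $l$. They are smooth in the wave vectors, since $|k+l|$ is close to $\sqrt2$, and they vanish if $K_k=K_l$.

Let $p$ be one of the vectors \eqref{e:five} and $k'=p+Q$. The flow \eqref{e:U} advects $\Psi_p$ and is advected by it. This contributes
\[
-\rmi\,(U\cdot p)\Big[\langle\rme^{\rmi Q\cdot x}\Psi_p,\Psi_{k'}\rangle+\frac{p\cdot Q}{2\sigma K_pK_{k'}}\Big]z_k\bar z_lz_p
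\]
to the numerator of \eqref{e:cubic}. Altogether, \eqref{e:cubic} equals
\begin{equation}\label{e:sum}
-\sum_{k-l+p=k'}\Big(\mathcal T_{klp}+\frac{K_k-K_l}{\sigma|k-l|^2}\,\Xi_{klp}\Big)z_k\bar z_lz_p .
\end{equation}
The sum runs over ordered triples from \eqref{e:five}, and the second term is omitted if $k=l$. The coefficient $\mathcal T_{klp}$ is symmetric in $k,p$ and smooth in the wave vectors and $R$, and
\[
\Xi_{klp}=\frac{(l\cdot\mathbf n)(p\cdot\mathbf n)}{2K_kK_l\|\Psi_{k'}\|^2}\Big[\langle\rme^{\rmi Q\cdot x}\Psi_p,\Psi_{k'}\rangle+\frac{p\cdot Q}{2\sigma K_pK_{k'}}\Big].
\]
These expressions are invariant under reflection of the wave vectors, which is why $s_+$ and $s_-$ each occur twice in \eqref{e:amp}.

{\bf Smoothness.} If $k,l\ne k_e$, then $\mathbf n=(1,0)$. For $l\neq k_e$, the vector $(k_e-l)/\theta$ is smooth and non-zero because $r>1$, and it is parallel to $(0,1)$ at $\theta=0$. Hence $\Xi$ is smooth in $(h,\theta,r)$, and $\Xi=1$ at $\theta=0$. The quotient $(K_k-K_l)/|k-l|^2$ is antisymmetric in $k,l$ and vanishes for vectors on the same circle. Its other values are
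\begin{itemize}
\item $1/h$ for $(k,l)=(k_b,k_a)$ and $(k_d,k_c)$;
\item $h$ for $(k,l)=(k_d,k_a)$ and $(k_b,k_c)$;
\item $h$ times a smooth function for $(k_e,k_a)$ and $(k_e,k_c)$, with the values $\iota_a/\gamma$ and $\iota_c/\gamma$ at $\theta=0$.
\end{itemize}
The singular value $1/h$ only occurs in monomials without $e$. For these terms, $Q=0$ and $\Xi=2\kappa^2=1/(1+\theta^2)$ at $h=0$.

The scaling in Proposition~\ref{p:CM} multiplies \eqref{e:sum} by $1/g_0$ for monomials that contain the factor $E$, and by $\eta/g_0$ otherwise. Since $\eta/(\sigma g_0h)=1+\theta^2$, all scaled coefficients are smooth, and the singular terms become $\pm1$ at $h=0$. This proves the form of the equations in (i), up to the values of $\mathcal T$. Replacing $h$ by $-h$ exchanges $k_a\leftrightarrow k_b$ and $k_c\leftrightarrow k_d$ and changes the sign of $\eta$. This proves (iii).

{\bf One roll.} It remains to evaluate $\mathcal T$ on the circle $K=1/2$ with $R=27/4$, where $\|\Psi_k\|^2=3(1+\sigma)/(2\sigma)$. By \eqref{e:adv}, a single roll $z_l\Psi_l+\mathrm{c.c.}$ generates only the temperature $-\frac13|z_l|^2\sin2x_3$. For any $k$, this contributes $-\frac34|z_l|^2z_k$ to the numerator of \eqref{e:cubic}. Thus $\mathcal T_{kkk}=g_0$, which proves (iv) and gives the coefficient of $E$ in $G_e$. At $\theta=0$ all five wave vectors coincide, so every $\mathcal T_{klp}$ equals $g_0$. Collecting the triples in \eqref{e:sum} now gives (ii).

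{\bf Two rolls.} Let $l\ne\pm k$, $\chi=2k\cdot l$, $Q=k+l$ and $S=|Q|^2+4=5+\chi$. Then
\[
u_k\cdot\nabla\Psi_l+u_l\cdot\nabla\Psi_k=(1-\chi)\big(\rmi Q\cos2x_3,\ \sin2x_3,\ \tfrac23\sin2x_3\big)\rme^{\rmi Q\cdot x}.
\]
The coefficient of $z_kz_l$ in $\Psi^{(2)}$ is $\Upsilon=(2\rmi Q|Q|^{-2}W\cos2x_3,\,W\sin2x_3,\,\Theta\sin2x_3)\rme^{\rmi Q\cdot x}$, where
\[
-\frac{S^2}{1+\chi}W+\frac{27}4\Theta=\frac{3(1-\chi)}\sigma,\qquad W-S\Theta=\frac23(1-\chi).
\]
The term $\langle\calN(\Upsilon,\Psi_{-l}),\Psi_k\rangle$ vanishes. Indeed, it is antisymmetric in $k,l$ by integration by parts, and symmetric by the reflection that exchanges $k$ and $l$. The other term is
\[
\langle\calN(\Psi_{-l},\Upsilon),\Psi_k\rangle=\langle\Upsilon,u_l\cdot\nabla\Psi_k\rangle=(1-\chi)\Big(\frac{3W}{4\sigma}+\frac{9\Theta}8\Big)=-\frac34f(\chi),
\]
with
\[
f(\chi)=(1-\chi)^2\,\frac{S^2+9(1+\chi)/\sigma+3(1+\chi)S/\sigma^2}{S^3-\frac{27}4(1+\chi)} .
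\]
Adding the contributions of the wave vectors $0$, $k+l$ and $k-l$, the coefficient of $|z_l|^2z_k$ is $-g_0\,g(\chi)$, where $g(\chi)=1+f(\chi)+f(-\chi)$. We have $f(1)=f'(1)=0$, $f(-1)=1$ and
\[
f'(-1)=-1+\frac{8+9/\sigma+12/\sigma^2}{16}-\frac{165}{256}=-g_* .
\]
Hence $g(1)=2$ and $g'(1)=g_*$. At $h=0$, the vector $k_e$ makes the angle $(r-1)\theta+\calO(\theta^3)$ with $k_a=k_b$, and the angle $(r+1)\theta+\calO(\theta^3)$ with $k_c=k_d$. Therefore
\[
g_1=2-\tfrac12g_*(r-1)^2\theta^2+\calO(\theta^4),\qquad g_2=2-\tfrac12g_*(r+1)^2\theta^2+\calO(\theta^4),
\]
which completes the proof of (i). \hfill$\square$

\section{Proof of Lemma~\ref{l:ex}}\label{a:ex}

All four derivatives are smooth in $(h,\theta,r)$, by Lemma~\ref{l:coef} and the implicit function theorem. In this appendix $A$, $B=1/A$ and $\ell$ are the values at the organising center, and a hat denotes the part of a quantity that is linear in $(I,E)$. Since $G_c=-G_d=\ell$,
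\begin{equation}\label{e:Dhat}
\hat\calD=\ell(\hat G_d-\hat G_c)+s_+s_-(B\hat A+A\hat B).
\end{equation}

{\bf The limit $h=0$.} By Lemma~\ref{l:coef}(i), \eqref{e:I} and \eqref{e:steady},
\[
\hat A=\varsigma I-g_1E,\qquad \hat B=\varsigma I+g_1E,\qquad \hat G_d-\hat G_c=-2I .
\]
Thus $\calD_I=\calD_E=0$ at $h=0$, for all $\theta$ and $r$. Substitution into $G_e$ gives $\calG_E=-1+\calO(h)$ and $\calG_I=-2\eta(\varsigma g_1+g_2)+\calO(h^2)$.

{\bf Parity.} The transformation of Lemma~\ref{l:coef}(iii) respects the constraint $\mu\in\calV$, because it inverts $\omega$. It exchanges $s_+$ with $s_-$, $A$ with $B$, and $G_c$ with $-G_d$. By the uniqueness in Lemma~\ref{l:org}, it maps the organising center of type $\varsigma$ for $h$ to the one for $-h$. It also preserves \eqref{e:I}, \eqref{e:steady} and $\det M$ on $\{E=0\}$. Hence $\calD_I$ is even in $h$, and so it is divisible by $h^2$. This proves the smoothness claims.

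{\bf The limit $\theta=0$.} Now $h=\gamma\eta$ and $\omega=1+2h+\calO(h^2)$. By Lemma~\ref{l:coef}(ii), at the organising center
\[
\mu_a-\mu_c=-(1-h^2)B-\eta A-\ell,\qquad \mu_b-\mu_d=(1-h^2)A-\eta B+\ell .
\]
The condition $\mu\in\calV$ gives
\[
A=1+\nu+\calO(h^2),\qquad B=1-\nu+\calO(h^2),\qquad \nu:=\eta+(1+\varsigma)h .
\]
From here on we omit terms $\calO(h^3)I$ and $\calO(h^2)E$. The linearisation of \eqref{e:steady} is
\begin{align*}
\eta\hat A-(1-2\eta)\hat B&=F_a:=-(4\eta-h^2+s_+\ell B)I-(2-\iota_a)E,\\
(1+2\eta)\hat A+\eta\hat B&=F_b:=-(4\eta+h^2-s_-\ell A)I-2E .
\end{align*}
Its determinant is $1-3\eta^2$, and
\[
(1-3\eta^2)(B\hat A+A\hat B)=m_bF_b-m_aF_a,
\]
where $m_a=(1+2\eta)A-\eta B$ and $m_b=(1-2\eta)B+\eta A$. We have $m_a=1+\nu+\eta+\calO(h^2)$ and $m_b=1-\nu-\eta+\calO(h^2)$. Using $AB=1$, we also have
\[
Bm_a=1+\eta+2\eta\nu+\calO(h^3),\qquad Am_b=1-\eta+2\eta\nu+\calO(h^3).
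\]
With $s_+s_-=1+2h^2-4\eta^2+\calO(h^4)$, this yields
\[
s_+s_-(B\hat A+A\hat B)=\big[8\eta(\nu+\eta)-2h^2+\ell(2+6h^2+4\eta\nu+2\eta^2)\big]I+\big[4(\nu+\eta)-\iota_a\big]E .
\]
Next, $\hat G_d-\hat G_c=-(1+\eta)C-(1-\eta)D-h^2(\hat A+\hat B)-\iota_cE$, and $\hat A+\hat B=2\varsigma I$ to leading order. Hence
\[
\ell(\hat G_d-\hat G_c)=-\big[2h^2+\ell(2+2h^2+4\eta^2)\big]I-\varsigma\iota_cE .
\]
Adding the two expressions as in \eqref{e:Dhat} gives
\begin{align*}
\calD_I&=8\eta(\nu+\eta)-4h^2+\varsigma(4h^2+4\eta\nu-2\eta^2)+\calO(h^3),\\
\calD_E&=4(\nu+\eta)-4\gamma h\Big(\frac1{(r-1)^2}+\frac{\varsigma}{(r+1)^2}\Big)+\calO(h^2).
\end{align*}
We insert $h=\gamma\eta$, with $\nu=(1+2\gamma)\eta$ for $\varsigma=1$ and $\nu=\eta$ for $\varsigma=-1$, and obtain the stated values. \hfill$\square$

\end{document}
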